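\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\G}{\Gamma}\newcommand{\eps}{\varepsilon}\newcommand{\dl}{\delta}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bm}{\mathbf m}\newcommand{\la}{\lessapprox}

\begin{document}
\title[Lattice points and moments of periods]{Lattice points spacing and moments of periods of Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

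\begin{abstract}
We show that the spherical and hyperbolic Fourier coefficients $c_n$ of a fixed Maass cusp form for an arbitrary lattice in $\mathrm{PSL}_2(\RR)$ satisfy $\sum_{|n|\le T}|c_n|^6\ll T^{2-\dl}$ with an absolute $\dl>0$. Thus the whole sixth moment is smaller than what the Weyl type bound allows for a single term. We obtain the exponents $29/24$ and $25/17$ for the third and the fourth moments. We also save a power over $T^{2/3}$ in the mean square on every interval $|n-T|\le T^\theta$ with $\theta<2/3$. No arithmetic and no spectral gap are used.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we estimate how often the Fourier coefficients of a fixed Maass form can be large. We cut the test vector defining a coefficient into short pieces, and use the lattice to move all pieces to one place. The pieces become oscillating functions indexed by points in a plane, and the crudest lattice points count shows that these points are well spaced. Bounding the scalar products of the pieces in absolute value gives estimates of Weyl strength. We go further by finding cancellation among the scalar products, over the lattice in one range and over the frequencies in the other.

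\subsection{Maass forms}
Let $Y=\G\backslash\mathbb H$ be a hyperbolic surface of finite area. Let $\phi$ be a non-constant $L^2$-normalized eigenfunction of the Laplacian on $Y$, cuspidal if $Y$ is not compact. The form $\phi$ is fixed throughout.

\subsubsection{Spherical Fourier coefficients}
Expanding $\phi$ in polar coordinates around a point of $Y$, and dividing by the normalized radial special functions, one obtains the spherical Fourier coefficients $c_n$ (see Section \ref{funct}). They satisfy $\sum_{|n|\le T}|c_n|^2\asymp T$ for large $T$ (see \cite{R1}), and conjecturally $c_n\ll|n|^\eps$. We prove, with an absolute $\dl>0$, that
\begin{gather}
\sum_{|n|\le T}|c_n|^6\ll T^{2-\dl},\label{six}\\
\sum_{|n|\le T}|c_n|^3\la T^{29/24},\qquad \sum_{|n|\le T}|c_n|^4\la T^{25/17},\label{low}\\
\sum_{|n-T|\le U}|c_n|^2\la T^{2/3}\big(U/T^{2/3}\big)^{\dl}\qquad(1\le U\le T^{2/3}).\label{short}
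\end{gather}
Here $A\la B$ means $A\ll B(\log T)^{O(1)}$. In particular $|c_n|^2\ll|n|^{2/3-\dl/3}$. The bound \eqref{short} saves a power for every $U=T^\theta$ with $\theta<2/3$. By the mean value above, this range of $\theta$ cannot be enlarged.

A. Reznikov and F. Su \cite{RS} deduced from lattice points counting that $\sum_{|n-T|\le T^{5/7}}|c_n|^2\ll T^{6/7}$; see \cite{V} for a dynamical approach. The best published bound known to us for general $\G$ is Reznikov's $\sum_{|n-T|\le T^{2/3}}|c_n|^2\ll T^{2/3+\eps}$ in \cite{R2}. It yields the exponents $4/3$, $5/3$, $7/3$ for the third, fourth and sixth moments.

For Hecke--Maass forms and CM points, Waldspurger's formula relates $|c_n|^2$ to a central $L$-value of degree four, so $c_n$ is an analog of $\zeta(\frac12+it)^2$. In this analogy the theorems of D. R. Heath-Brown \cite{HB} and M. Jutila \cite{J} (see \cite{PC} for general level) correspond to the exponents $5/4$, $3/2$, $2$. For the zeta function these were recently improved by A. de Faveri and M. Pandey \cite{FP}, who use new large values estimates to replace $5/4$ by $5/4-1/60$, and $2$ by $2-520/445121$. This is the closest earlier work. Our exponents $5/4-1/24$, $3/2-1/34$ and $2-\dl$ pass the same barriers, for every lattice and every point.

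Several ideas below are borrowed. The cutting of the test vector is a version of Jutila's transformation over Farey arcs \cite{J}, and as there it is followed by the Hal\'asz--Montgomery argument. Keeping the oscillation in the resulting off-diagonal terms is central in \cite{GM}; compare also \cite{HMQ}. Lemma \ref{vino} is Vinogradov's method (see \cite[\S8.5]{IK}), adapted to well spaced real points and combined with the double large sieve of \cite{BI}. Corollary \ref{flat} is an analog of H. Iwaniec's theorem \cite{I}, and $L^4$-norms enter it much as they do in \cite{RS}.

We fall far short of the conjecture $c_n\ll|n|^\eps$. Our $\dl$ is effective but extremely small, and \eqref{short} is not a Lindel\"of on average bound when $U=T^\theta$, $\theta<2/3$.

\section{Representation theory}
Let $G=\mathrm{PSL}_2(\RR)$ act on the projective line, and let $K=\mathrm{PSO}(2)$, $X=\G\backslash G$, $e(x)=e^{2\pi ix}$. A lattice in $\mathrm{PGL}_2(\RR)$ is replaced by its intersection with $G$. For $s\in\mathbb C$ with real part $\sigma$, let $V_s$ be the space of smooth $s$-densities on the projective line. In the line model the action is $\pi(g^{-1})v=(g')^s\,v\circ g$, and the $K$-types are $e_n(x)=e^{2in\arctan x}(1+x^2)^{-s}$.

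By an automorphic representation we mean a continuous $G$-map $\nu:V_s\to C^\infty(X)$, $v\mapsto\phi_v$, whose image is irreducible and infinite-dimensional, and cuspidal if $X$ is not compact. A Maass form of eigenvalue $s(1-s)$ gives such a map. The principal series is the case $\sigma=1/2$, where we take $\nu$ isometric. The complementary and the discrete series are also allowed. In all cases the raising and lowering operators show that $\|\phi_{e_n}\|_2\asymp(1+|n|)^{1/2-\sigma}$ whenever $\phi_{e_n}\neq0$.

For $o\in X$ put $I_o(v)=\phi_v(o)$. We need only two standard properties:
\begin{equation}\label{ax}
I_o(v)=I_{og}\big((g')^s\,v\circ g\big),\qquad |I_o(v)|\ll\|v\|_{C^{N_0}}\quad\text{if }\operatorname{supp}v\subset[-2,2].
\end{equation}
The second holds for some $N_0$, uniformly in $o$, by the Sobolev inequality and the decay of cusp forms.

Fix $\psi\in C_c^\infty(-1,1)$ with $\sum_{j\in\ZZ}\psi(x-j)=1$. Let $L\ge1$ and $\operatorname{supp}v\subset[-2,2]$. Apply \eqref{ax} to each $\psi(Lx-j)v(x)$, with $g(x)=(x+j)/L$. This gives $|I_o(v)|\ll L^{1-\sigma}\sum_{a\le N_0+1}L^{-a}\|v^{(a)}\|_1$. By the Hahn--Banach theorem there are functions $f_a=O(1)$ on $[-2,2]$, depending on $o$ and $L$, with
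\begin{equation}\label{hb}
I_o(v)=L^{1-\sigma}\sum_{a\le N_0+1}L^{-a}\int f_a\,v^{(a)}\,dx .
\end{equation}

\section{Spherical periods}
\subsection{Equivariant functionals}\label{funct}
Let $x_0K\subset X$ be a $K$-orbit. Integration over it against a character of $K$ is an equivariant functional on $V_s$, hence a multiple of the model functional which extracts the coefficient of some $e_n$. Evaluating on $e_n$ shows that the multiple is $\phi_{e_n}(x_0)$. We put $c_0=\phi_{e_0}(x_0)$ and
$$c_n=|n|^{\sigma-1/2}\phi_{e_n}(x_0)\qquad(n\ne0).$$
For the principal series these are the coefficients of \cite{RS}, indexed by half the weight.

\begin{theorem}\label{main}
There is an absolute constant $\dl>0$ such that \eqref{six}, \eqref{low} and \eqref{short} hold for $T\ge2$, for every lattice $\G\subset G$, every automorphic representation $\nu$ and every $x_0\in X$. The implied constants depend on $\G$, $\nu$ and $x_0$.
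\end{theorem}

We prove a local statement which also covers the other periods. Let $Q$ be a real polynomial of degree at most two, with discriminant $d$. Suppose $Q>0$ on a compact interval, and let $\chi$ be smooth and supported in its interior. Let $\varphi'=1/Q$ on this interval, and put
$$c(n)=n^{\sigma-1/2}I_{x_0}\big(\chi\,e(n\varphi)\big),\qquad n\ge1 .$$

\begin{theorem}\label{local}
The numbers $c(n)$ satisfy \eqref{short}. If $d\ne0$, they also satisfy \eqref{six} and \eqref{low}.
\end{theorem}

This implies Theorem \ref{main}. Indeed, let $w(x)=-1/x$ and choose $\chi_0\in C_c^\infty(\RR)$ with $\chi_0+\chi_0\circ w=1$. Then $\phi_{e_n}(x_0)=I_{x_0}(\chi_0e_n)\pm I_{x_0w}(\chi_0e_n)$, and both terms have the above form with $Q=2\pi(1+x^2)$. For $n<0$ use the conjugate representation $v\mapsto\overline{\phi_{\bar v}}$.

In the rest of this section we prove Theorem \ref{local}. Conjugating $\G$, we assume $x_0=\G e$. We consider $T\le n\le2T$ with $T$ large.

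\subsubsection{Cutting the test vector}
Call a family of functions \emph{admissible} if they are supported in $[-2,2]$ and their derivatives of each order are bounded independently of all parameters. Let $M_0\le M\le T$, with $M_0$ a large constant, and put
$$L=T/M,\qquad b_j(x)=(x+j)/M .$$
We keep the $O(M)$ integers $j$ for which $b_j[-1,1]$ meets $\operatorname{supp}\chi$.

The points $x_0b_j$ lie within distance $\log M+O(1)$ of $x_0$. This part of $X$ is covered by $O(\log T)$ balls of any fixed radius, since each dyadic range of heights in a cusp needs $O(1)$ of them. So the indices split into $O(\log T)$ \emph{classes}, such that within a class
$$x_0g_j=o,\qquad g_j=b_jh_j,$$
where $o$ is independent of $j$ and $h_j$ lies in a small fixed neighborhood of the identity. From now on $i,j$ run over one class. Put $\varphi_j=\varphi\circ g_j$ and $\theta_j=\varphi_j(0)=\varphi(j/M)+O(1/M)$.

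\begin{proposition}\label{cut}
For $T\le n\le2T$, the number $c(n)$ is a sum of $O(\log T)$ terms
$$\alpha_n(L/M)^{1/2}\sum_j\int f\,w_j\,e(n\varphi_j)\,dx,\qquad\alpha_n=O(1).$$
Here $|f|\le1$ is supported in $[-2,2]$, the $w_j$ are admissible, and neither depends on $n$.
\end{proposition}
\begin{proof}
Insert $\sum_j\psi(Mx-j)=1$ in the definition of $c(n)$. By \eqref{ax}, a class contributes $n^{\sigma-1/2}M^{-s}I_o(\sum_jw_je(n\varphi_j))$, with $w_j=(h_j')^s(\psi\circ h_j)(\chi\circ g_j)$. Now apply \eqref{hb}. The derivatives of $M\varphi_j$ are bounded, so $L^{-a}(w_je(n\varphi_j))^{(a)}$ equals $e(n\varphi_j)$ times a polynomial in $n/T$ with admissible coefficients. Finally, $T^{\sigma-1/2}M^{-\sigma}L^{1-\sigma}=(L/M)^{1/2}$.
\end{proof}

For $g\in G$, the function $Q^g=(Q\circ g)/g'$ is again a polynomial of degree at most two and discriminant $d$. We have $\varphi_j'=1/(Mq_j)$, where $q_j=Q^{g_j}/M=(Q\circ g_j)/h_j'\asymp1$ on $[-4,4]$. Hence
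\begin{equation}\label{q}
q_j(x)=A_j(1+r_jx)^2-\frac{d\,x^2}{4M^2A_j},\qquad A_j\asymp1,\quad r_j=-\frac{h_j''(0)}{2h_j'(0)}+O\Big(\frac1M\Big).
\end{equation}
We may assume $|r_j|\le1/10$. For $t\in[T,2T]$ and $z=(r,y)$ put
$$z_j(t)=\Big(r_j,\sqrt{t/(TA_j)}\Big),\qquad S_\eps(z,x)=\int_0^x\frac{y^2\,d\xi}{(1+r\xi)^2-\eps y^4\xi^2}.$$
The points $z_j(t)$ lie in a fixed rectangle $\cR=[-\frac1{10},\frac1{10}]\times[C^{-1},C]$, and
\begin{equation}\label{S}
t\varphi_j(x)=t\theta_j+LS_\eps(z_j(t),x),\qquad \eps=\frac{dT^2}{4M^2t^2},\qquad S_0(z,x)=\frac{y^2x}{1+rx}.
\end{equation}

We call $i,j$ \emph{neighbors} if $|r_i-r_j|<m_0/M$, where $m_0$ is a large constant. Any other pair has a \emph{size} $m=2^km_0\le M$, defined by $m\le M|r_i-r_j|<2m$. For such a pair, \eqref{q} gives on $[-4,4]$
\begin{equation}\label{ratio}
|(q_i/q_j)'|\asymp m/M,\qquad (q_i/q_j)^{(k)}\ll_k m/M\quad(k\ge1).
\end{equation}

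\subsection{Oscillating integrals}
In the plane we use the maximum norm. Squares are half-open and parallel to the axes.

\subsubsection{Stationary phase asymptotic}
For $t,u\in[T,2T]$ put
$$\cK_{ij}(t,u)=\int w_i\overline{w_j}\,e(t\varphi_i-u\varphi_j)\,dx .$$

\begin{lemma}\label{stat}
Let $M\le T^{2/5}$ and let $(i,j)$ have size $m$. Then either $\cK_{ij}=O(T^{-10})$ throughout, or
$$\cK_{ij}(t,u)=\frac{e(\Psi(t,u))}{(Lm/M)^{1/2}}\int_{\RR^2}\omega_{ij}(\xi)\,e\Big(\xi_1\log\frac tu+\xi_2\log\frac uT\Big)d\xi+O(T^{-10}).$$
Here $|\omega_{ij}|$ has a majorant of integral $O(1)$ depending only on $m/M$. The function $\Psi=\Psi_{ij}$ is smooth and homogeneous of degree one on $[T/4,4T]^2$, and
\begin{equation}\label{Psi}
\Psi_{tu}=\pm\big(d(t^2+u^2)+\beta tu\big)^{-1/2},\quad\beta\asymp m^2,\qquad\Psi_u=-\theta_j+O(1/m).
\end{equation}
In particular $\cK_{ij}\ll(Lm/M)^{-1/2}$.
\end{lemma}
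\begin{proof}
Put $\Delta=m/M$, so that $L\Delta\ge T^{1/5}$. The derivative of the phase is $\frac u{Mq_i}(t/u-q_i/q_j)$. By \eqref{ratio} it has at most one zero $x^*=x^*(t/u)$ in $[-3,3]$. If there is none, integration by parts gives $O(T^{-10})$.

Otherwise stationary phase gives $(L\Delta)^{-1/2}e(\Psi)W(x^*,u/T)+O(T^{-10})$. Here $\Psi$ is the critical value, and $W$ has bounded derivatives and vanishes for $|x^*|>2$. Insert a smooth cutoff in $u/T$. As a function of $(\log(t/u),\log(u/T))$, the amplitude is then a bump adapted to a $\Delta\times1$ rectangle. Its Fourier transform is $\ll\Delta(1+\Delta|\xi_1|)^{-2}(1+|\xi_2|)^{-2}$.

We have $\Psi_u=-\varphi_j(x^*)$, and $x^*$ is a root of $p=uq_i-tq_j$. Hence $\partial_tx^*=q_j(x^*)/p'(x^*)$ and $\Psi_{tu}=-1/(Mp'(x^*))=\pm(M^2\operatorname{disc}p)^{-1/2}$. By \eqref{q} this is the stated formula, with $\beta=4A_iA_jM^2(r_i-r_j)^2+O(1)$.

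Write $\Psi=ug(t/u)$. The formula prescribes $g''$, and since $m_0$ is large it extends $\Psi$ to $[T/4,4T]^2$. The second derivatives are $O(1/(Tm))$, and $\Psi_u=-\theta_j+O(1/M)$ at one point. The last claim in \eqref{Psi} follows.
\end{proof}

\subsubsection{Vinogradov's method}
Let $\cD=\{a\in\ZZ_{\ge0}^2:1\le|a|\le D\}$, where $|a|=a_1+a_2$, and let $\bm(\zeta)=(\zeta^a)_{a\in\cD}$. Let $C_0$ be the number of $a\in\ZZ^2_{\ge0}$ with $|a|<160$. What matters in the next lemma is that $C_0$ does not depend on $D$.

\begin{lemma}\label{vino}
There is an integer $k=k(D)\ge D$ with the following property. Let $F\ge1$. Let $\mu,\mu'$ be finitely supported measures on $[0,1)^2$, giving mass at most $\ell^2$ to each square of side $\ell\ge F^{-1/80}$. Let $\Theta$ be a real $\cD\times\cD$ matrix of norm at most $F$, with a minor $\Delta\neq0$. Then for $|\alpha|,|\alpha'|\le1$,
$$\Big|\iint\alpha(\zeta)\alpha'(\zeta')\,e\big(\bm(\zeta)\cdot\Theta\bm(\zeta')\big)\,d\mu\,d\mu'\Big|^{2k^2}\ll_D F^{2C_0}/|\Delta| .$$
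\end{lemma}
\begin{proof}
For $2k$ points put $Z=\sum_{l\le k}(\bm(\zeta_l)-\bm(\zeta_{k+l}))$. We first show that, for suitable $k$ and any cube $\mathcal C\subset\RR^\cD$ of side $1/F$,
\begin{equation}\label{mv}
\mu^{2k}\{Z\in\mathcal C\}\ll F^{C_0-|\cD|}.
\end{equation}
Fix a smooth compactly supported $\Omega\ge0$ on $\RR^\cD$, with $\widehat\Omega\ge0$ and $\Omega\ge1$ on $[-1,1]^\cD$. With $\hat\mu(\xi)=\int e(\xi\cdot\bm)\,d\mu$, put
$$\cI_k(\mu)=\int\Omega(FZ)\,d\mu^{2k}=\int|\hat\mu(F\xi)|^{2k}\widehat\Omega(\xi)\,d\xi .$$
Translating $Z$ cannot increase the first integral, so it suffices to bound $\cI_k(\mu)$.

On a unit square whose closure contains the origin, van der Corput's lemma for polynomials gives $\int e(\xi\cdot\bm(\zeta))d\zeta\ll(1+|\xi|)^{-1/D}$ (see \cite[Proposition 2.1]{SW}). Fix $k_0>D|\cD|$. By Fourier inversion, for $2k_0$ independent uniform points of such a square, $Z$ has a bounded density with bounded support.

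Let $q=\lfloor F^{1/(160D)}\rfloor$. For a square $\cS$ of the $q^{-i}$-grid, $0\le i\le D$, the measure $\mu_\cS=q^{2i}\mu|_\cS$ has mass at most one. For $i<D$ it is the average of the $\mu_{\cS'}$ over the $q^2$ subsquares $\cS'$ of the next grid. We claim that
\begin{equation}\label{step}
\cI_{k+k_0}(\mu_\cS)\ll\max_{\cS'}\cI_k(\mu_{\cS'})\prod_{a\in\cD}\frac{\max(q^{-(i+1)|a|},F^{-1})}{\max(q^{-i|a|},F^{-1})}.
\end{equation}
Apply Jensen's inequality to the factor $|\hat\mu_\cS|^{2k}$. For some $\cS'$, the left side is then at most $\iint\Omega(F(Z_1+Z_2))\,d\mu_\cS^{2k_0}d\mu_{\cS'}^{2k}$. For fixed $Z_1$ the inner integral is at most $\cI_k(\mu_{\cS'})$.

Expand the monomials around a corner $\zeta_0$ of $\cS'$. The inner integral vanishes unless the first $2k_0$ points satisfy
$$\sum_l\pm\big(q^i(\zeta_l-\zeta_0)\big)^a\ll\max(q^{-|a|},q^{i|a|}/F)\qquad(a\in\cD).$$
Up to constants, these conditions persist if each point moves by $q^{-i-D}$. As $q^{-i-D}\ge F^{-1/80}$, we may therefore replace $\mu_\cS$ by the uniform measure on $\cS$. The bounded density now gives the factor $\prod_a\min(1,\max(q^{-|a|},q^{i|a|}/F))$, which is the product in \eqref{step}.

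Iterate \eqref{step} for $i=0,\dots,D-1$, and take $k=Dk_0$. The products telescope to $\prod_a\max(q^{-D|a|},F^{-1})\ll F^{C_0-|\cD|}$. This proves \eqref{mv}.

Denote the integral in the lemma by $\Sigma$. Two applications of H\"older's inequality give
$$|\Sigma|^{k^2}\le\Big|\iint\tilde\alpha\,\tilde\alpha'\,e\Big(\sum_{l\le k}\bm(\zeta_l)\cdot\Theta\sum_{l\le k}\bm(\zeta'_l)\Big)d\mu^k\,d\mu'^k\Big|,$$
where $\tilde\alpha,\tilde\alpha'$ are functions of the respective $k$-tuples, bounded by one. The double large sieve \cite[Lemma 2.4]{BI} states that for vectors with $|x_l|\le X_l$, $|y_l|\le Y_l$,
$$\Big|\sum_{x,y}a_xb_ye(x\cdot y)\Big|^2\ll\prod_l(1+X_lY_l)\sum_{|x_l-x'_l|\le1/Y_l}|a_xa_{x'}|\sum_{|y_l-y'_l|\le1/X_l}|b_yb_{y'}| .$$
Use it in the orthonormal bases of the singular value decomposition of $\Theta$, with $X_l\asymp1$ and $Y_l\asymp1+s_l$, where $s_l\le F$ are the singular values. Put $\mathcal V=\prod(1+s_l)\ge|\Delta|$. Each of the last two sums is at most the measure of the event that $Z$ lies in a box with sides $\asymp(1+s_l)^{-1}$. Covering the box by cubes, \eqref{mv} bounds this by $O(F^{C_0}/\mathcal V)$. So $|\Sigma|^{2k^2}\ll F^{2C_0}/\mathcal V$.
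\end{proof}

\subsubsection{Cancellation over well spaced points}
The derivative $\partial_x(S_0(z,x)-S_0(z',x))$ is, on $[-4,4]$, a smooth positive factor $\asymp1$ times
\begin{equation}\label{lin}
(y-y')(1+r'x)-y'(r-r')x .
\end{equation}
The coefficient vector of this linear polynomial has norm $\asymp|z-z'|$. Hence for admissible $w,w'$,
\begin{equation}\label{decay}
\int w\overline{w'}\,e\big(LS_0(z,x)-LS_0(z',x)\big)dx\ll(1+L|z-z'|)^{-1/2}.
\end{equation}
If $z\ne z'$ and \eqref{lin} has a zero in $[-4,4]$, then both $|r-r'|$ and the absolute value of the slope are $\asymp|z-z'|$. Substitution shows that the critical value is $(y-y')^2/(r-r')$.

\begin{proposition}\label{two}
There is an absolute $\dl_0\in(0,1/100)$ with the following property. Let $\cS,\cS'$ be squares of side $\eta\ll1$ at distance $\asymp\eta$. Let $F=L\eta$ be large, $N\ge F^{1/20}$, and $|\eps|,|\eps'|\le\eta F^{-1/20}$. Let $(z_i)$ and $(z_j')$ be families in $\cS\cap\cR$ and $\cS'\cap\cR$. Suppose each has at most $N$ ordered pairs, diagonal included, at distance $\le\eta N^{-1/2}$. Then for admissible $w_i,w_j'$,
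$$\sum_{i,j}\int w_i\overline{w'_j}\,e\big(LS_\eps(z_i,x)-LS_{\eps'}(z'_j,x)\big)dx\ll N^2F^{-1/2-\dl_0},$$
and each term is $O(F^{-1/2})$.
\end{proposition}
\begin{proof}
Put $J=2C_0+2$, $D=J(J+1)$, $k=k(D)$, $\dl_0=1/(6k^2)$ and $\rho=F^{-1/D}$. Use the coordinates $\zeta=z/\eta$, $\zeta'=z'/\eta$. The phase is $F$ times a function of $(\zeta,\zeta',x)$ with bounded derivatives. Setting $\eps=\eps'=0$ changes this function by $O(F^{-1/20})$ in each $C^l$ norm.

Cut both squares into squares of side $\rho$, and fix a pair of these containing points of the families. If, at their corners, \eqref{lin} has no zero in $[-3,3]$, then all the corresponding integrals are $O(F^{-1})$. Otherwise there is one non-degenerate critical point in $[-4,4]$, and it moves by $O(\rho)$ over the pair of squares. By stationary phase the integrals equal
$$F^{-1/2}\big(\alpha_i\alpha'_j\,e(F\,\Xi(\zeta_i,\zeta'_j))+O(\rho)\big),\qquad\alpha_i,\alpha'_j=O(1).$$
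This gives the bound on a single term. By the implicit function theorem, the critical value $\Xi$ is within $O(F^{-1/20})$ of $(\zeta_2-\zeta_2')^2/(\zeta_1-\zeta'_1)$ in each $C^l$ norm.

Rescale the two small squares to $[0,1)^2$, and expand $F\,\Xi$ at the corners to degree $D$. The error is $O(\rho)$. Absorb the terms depending on only one of the points into $\alpha_i,\alpha'_j$. What remains is $\bm\cdot\Theta\bm'$, with
$$\Theta_{ab}=F\rho^{|a|+|b|}\,\partial_\zeta^a\partial_{\zeta'}^b\Xi/(a!\,b!)\qquad(|a|+|b|\le D),$$
and the other entries zero. Thus $\|\Theta\|\le F$. Take the rows $a=(l,1)$ and columns $b=(l',1)$ with $0\le l,l'<J$. For the unperturbed function the Taylor coefficients are $-2(-1)^l\binom{l+l'}l(\zeta_1-\zeta_1')^{-l-l'-1}$. The Pascal matrix has determinant one and $|\zeta_1-\zeta'_1|\asymp1$. So this minor of $\Theta$ has absolute value $\asymp F^J\rho^{J(J+1)}=F^{2C_0+1}$.

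Each family has at most $N$ members. Discard the points in those squares of the $N^{-1/2}$-grid (in the coordinates $\zeta$) which hold more than $F^{\dl_0}$ points. At most $NF^{-\dl_0}$ points of each family are lost, at a cost $O(N^2F^{-1/2-\dl_0})$.

Give each remaining point the mass $(9F^{\dl_0}N\rho^2)^{-1}$. Since $N^{-1/2}/\rho\le F^{-1/80}$, the measure on each rescaled small square satisfies the hypothesis of Lemma \ref{vino}. That lemma saves $F^{-1/(2k^2)}=F^{-3\dl_0}$. Summing over the $O(\rho^{-4})$ pairs of small squares, we get $\ll N^2F^{-1/2}(F^{2\dl_0-3\dl_0}+\rho)$.
\end{proof}

We apply this through the Whitney decomposition. Take nested dyadic grids with smallest mesh $\eta_0$. Two points either lie in equal or adjacent $\eta_0$-squares, or lie in exactly one pair of non-adjacent squares of the same size with adjacent parents. We call the latter \emph{Whitney pairs}. A region of diameter $\ell\ge\eta_0$ gives rise to $O(\ell^2/\eta_0^2)$ of them.

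\subsection{Geometric side}
\subsubsection{Lattice points counting}
We use only the bound $\#\{\gamma\in\G:\|\gamma\|\le m\}\ll m^2$, which follows from discreteness by comparing volumes.

\begin{lemma}\label{count}
{\rm(a)} For $m\ge1$, an interval of length $m/M$ contains $r_j$ for $O(m)$ indices $j$. So each index has $O(1)$ neighbors, and there are $O(Mm)$ pairs of size $m$.

{\rm(b)} For $t,u\in[T,2T]$ and $\eta>0$, the number of pairs of non-neighbors with $|z_i(t)-z_j(u)|\le\eta$ is $O(M^2\eta^2)$.
\end{lemma}
\begin{proof}
The element $\gamma=g_ig_j^{-1}=b_ih_ih_j^{-1}b_j^{-1}$ lies in $\G$. The number $-h''(0)/2h'(0)$ is the ratio of the entries in the bottom row of $h$. So by \eqref{q}, the lower left entry of $h_ih_j^{-1}$ is $O(|r_i-r_j|+1/M)$. It follows that $\|\gamma\|\ll1+M|r_i-r_j|$. Since $g_i(0)=(i+O(1))/M$, the pair $(\gamma,j)$ leaves $O(1)$ choices for $i$. This proves (a) for $m=1$, and hence for all $m$.

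For (b), consider pairs of size $m\le M\eta$, and fix one of the $O(m^2)$ possible $\gamma$. We have $q_i/q_j=(Q^\gamma/Q)\circ g_j$ and $A_i/A_j=t/u+O(\eta)$. By \eqref{ratio}, on $g_j[-1,1]$,
$$Q^\gamma/Q=t/u+O(\eta),\qquad|(Q^\gamma/Q)'|\gg m .$$
The function $Q^\gamma/Q$ takes each value at most twice, so these conditions define a set of measure $O(\eta/m)$. The intervals $g_j[-1,1]$ have length $\asymp1/M$ and bounded overlap, so there are $O(M\eta/m)$ indices $j$. Thus size $m$ contributes $O(mM\eta)$ pairs. Sum over $m$.
\end{proof}

\subsubsection{$L^4$-norm}
Let $\cZ$ be a finite family of points in $\cR$. For $f$ as in Proposition \ref{cut} and admissible $w_z$, put
$$\Sigma(\cZ)=\sum_{z\in\cZ}\Big|\int f\,w_z\,e(LS_0(z,x))\,dx\Big|^2 .$$
Let $\cB(\cZ)$ be the supremum of the operator norms of the Gram matrices of the functions $w_ze(LS_0(z,\cdot))$, as the $w_z$ range over a fixed, sufficiently large admissible set.

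\begin{lemma}\label{L4}
For a grid of squares $\cS$ of side $\eta\in[1/L,c]$, with $c$ a small constant, we have $\Sigma(\cZ)\la\big(\sum_\cS\cB(\cZ\cap\cS)^2\big)^{1/2}$.
\end{lemma}
\begin{proof}
Put $\mathcal E(r,\alpha)=\int f(x)e(L\alpha x/(1+rx))dx$. H\"ormander's theorem \cite{H} concerns a smooth real phase $S(z,x)$, $z\in\RR^2$, with $\det(\partial_x\nabla_zS,\partial_x^2\nabla_zS)\ne0$. It states that on compact sets the kernel $e(LS)$ has $L^4\to L^4$ norm $O(L^{-1/2}\log^{1/4}L)$. Our gradient is $(-\alpha\xi^2,\xi)$ with $\xi=x/(1+rx)$, so the theorem applies for $\alpha>0$.

Restrict $L|\mathcal E|^2$ to a compact neighborhood of $\{(r,y^2):(r,y)\in\cR\}$. Let $\cG(r,y)$ be one plus its Hardy--Littlewood maximal function in $\alpha$, evaluated at $\alpha=y^2$. Then $\|\cG\|_2\la1$ near $\cR$.

Fix a square $\cS$ meeting $\cR$ and a point $z_0=(r_0,y_0)\in\cS$, and put $F=L\eta$. In the variable $\xi=x/(1+r_0x)$, write $f\,e(LS_0(z_0,x))dx=f_0(\xi)d\xi$. Then $\hat f_0(\tau)=\mathcal E(r_0,y_0^2-\tau/L)$. Using Plancherel's theorem for $|\tau|\gg L$, we get
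$$\int|\hat f_0(\tau)|^2(1+\tau^2/F^2)^{-1}d\tau\ll\eta\,\cG(z_0).$$
Let $g=\sum_{z\in\cZ\cap\cS}a_zw_z\,e(LS_0(z,x)-LS_0(z_0,x))$. Then $F^{-1}dg/d\xi$ has the same form, with other admissible amplitudes. By Cauchy--Schwarz on the Fourier side,
$$\Big|\int f_0g\,d\xi\Big|^2\ll\eta\,\cG(z_0)\big(\|g\|_2^2+F^{-2}\|g'\|^2_2\big)\ll\eta\,\cG(z_0)\,\cB(\cZ\cap\cS)\sum|a_z|^2 .$$
By duality and averaging over $z_0$, we get $\Sigma(\cZ\cap\cS)\ll\cB(\cZ\cap\cS)\|\cG\|_{L^2(\cS)}$. Sum over $\cS$ by Cauchy--Schwarz.
\end{proof}

Let $T^{1/2}\le U\le T$, and let $\mathcal T\subset[T,2T]$ be $U$-separated. Use Proposition \ref{cut} with $M=U$. For $t\in\mathcal T$ and $|n-t|\le U$, write
$$e(n\varphi_j)=e(t\varphi_j)\,e((n-t)\theta_j)\,e\big((n-t)(\varphi_j-\theta_j)\big).$$
Expand the last factor in powers of $(n-t)/M$. The $k$-th term multiplies $w_j$ into $C^k/k!$ times an amplitude which is admissible uniformly in $k$. Since $L\le M^2$, the factor $e(LS_\eps-LS_0)$ from \eqref{S} can also be put into the amplitude. An interval of length $1/M$ modulo one contains $O(1)$ of the $\theta_j$, so the large sieve gives
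\begin{equation}\label{red}
\sum_{t\in\mathcal T}\sum_{|n-t|\le U}|c(n)|^2\la L\sup\Sigma\big((z_j(t))_{j,\,t\in\mathcal T}\big).
\end{equation}
The supremum is over classes, $f$ and amplitudes. Taking $U=T$ and estimating trivially, we recover $\sum_{T\le n\le2T}|c(n)|^2\la T$.

\begin{corollary}\label{flat}
For $T^{1/2}\le U\le T^{2/3}$ and $k=|\mathcal T|$, the left side of \eqref{red} is $\la kU+k^{1/2}TU^{-1/2}$.
\end{corollary}
\begin{proof}
Use Lemma \ref{L4} with $\eta=1/L$, bounding $\cB$ by the number of points. We must count the pairs with $|z_i(t)-z_j(u)|\le1/L$. By Lemma \ref{count}, non-neighbors give $O(k^2M^2/L^2)$. Neighbors give $O(kM)$, because $i,j,t$ determine $u$ up to $O(U)$.
\end{proof}

\subsubsection{Cancellation over frequencies}
Let $E\subset[T,2T]$ be a set of at most $R$ integers, and let $|a_n|\le1$. Consider the Hermitian form
$$\cH=\sum_{i,j\text{ not neighbors}}\ \sum_{t,u\in E}a_t\overline{a_u}\,\cK_{ij}(t,u).$$

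\begin{proposition}\label{herm}
{\rm(a)} If $T^{1/18}\le M\le T^{2/5}$, then $\cH\ll R^2M^2L^{-1/2-\dl_0/8}$.

{\rm(b)} Let $d\neq0$, $M\le T^{1/6}$ and $U=(TM)^{1/2}$. If each interval of length $U$ contains at most $B$ points of $E$, then $\cH\la MR\cdot B^{3/4}M^{17/16}T^{-1/16}$.
\end{proposition}
\begin{proof}
(a) Fix $t,u$, and decompose the pairs $(z_i(t),z_j(u))$ with $\eta_0=L^{-\dl_0/4}$. By Lemmas \ref{stat} and \ref{count}(a), non-neighbors in equal or adjacent $\eta_0$-squares contribute
$$\ll\sum_{m\ll M\eta_0}Mm(Lm/M)^{-1/2}\ll M^2L^{-1/2}\eta_0^{1/2}.$$
By \eqref{S} and Lemma \ref{count}, Proposition \ref{two} applies to each Whitney pair with $N\asymp M$. These pairs contribute $\ll\eta_0^{-3}M^2L^{-1/2-\dl_0}$. This includes $O(M)$ pairs of neighbors, whose removal costs $O(M(L\eta_0)^{-1/2})$. Now sum over $t,u$.

(b) Fix the size $m$. By Lemma \ref{stat} it suffices to prove
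\begin{equation}\label{goal}
\sum_{i,j}\Big|\sum_{t,u\in E}a_tb_u\,e(\Psi_{ij}(t,u))\Big|\la Mm^{1/2}RB^{3/4}T^{7/16}M^{1/16}
\end{equation}
for all $|a_t|,|b_u|\le1$ independent of $i,j$. Indeed, $(Lm/M)^{-1/2}=M(Tm)^{-1/2}$.

Put $H=m(UT)^{1/2}\le T^{23/24}$ and $h=cm/H$, with $c$ a small constant. Cut the range of $t$ into intervals $I=[t_I,t_I+H)$. Cut the range of $u$ into intervals $C_l=[u_l,u_{l+1})$, where $u_l=T(1+lh)^2$. These have length $\asymp Tm/H\le H$. By \eqref{Psi}, the difference
$$\Psi(t,u)-\Psi(t,u_l)-(u-u_l)\Psi_u(t_I,u_l)$$
is bounded, with all its derivatives, in the rescaled coordinates near $I\times C_l$. We remove it by a Fourier series in these coordinates. The Fourier coefficients have a common summable majorant, and each term changes $a_t,b_u$ by unimodular factors independent of $i,j$. So it suffices to bound $\sum_{i,j,I,l}|\Sigma_1\Sigma_2|$, where
$$\Sigma_1=\sum_{u\in E\cap C_l}b_u\,e\big(u\Psi_u(t_I,u_l)\big),\qquad\Sigma_2=\sum_{t\in E\cap I}a_t\,e(\Psi(t,u_l)).$$

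Fix $l$. There are $O(MmT/H)$ triples $(i,j,I)$. For fixed $i,j$, the points $\Psi_u(t_I,u_l)$ are $\gg H/(Tm)$ apart and lie within $O(1/m)$ of $-\theta_j$. So an interval of length $H/(Tm)$ modulo one contains $O(M)$ of all these points: there are $O(M/m)$ choices of $j$, then $O(m)$ of $i$, then $O(1)$ of $I$. The large sieve gives $\sum_{i,j,I}|\Sigma_1|^2\ll(MmT/H)|E\cap C_l|$. By H\"older's inequality, and since $|E\cap C_l|^{2/3}\le|E\cap C_l|$,
\begin{equation}\label{43}
\sum_{i,j,I,l}|\Sigma_1|^{4/3}\ll Mm\,RT/H .
\end{equation}
We claim that for each $i,j$,
\begin{equation}\label{44}
\sum_{I,l}|\Sigma_2|^4\la HRB^3M^{3/4}T^{1/4}.
\end{equation}
H\"older's inequality, \eqref{43} and \eqref{44} then give \eqref{goal}.

To prove \eqref{44}, put $\tilde\Psi(x,y)=\Psi(Tx^2,Ty^2)$. By \eqref{Psi},
$$\tilde\Psi_{xy}=F\big(1+\kappa(x^2/y^2+y^2/x^2)\big)^{-1/2},\qquad|F|\asymp T/m,\quad\kappa=d/\beta .$$
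Here $|\kappa|\asymp m^{-2}$ is small and non-zero; this is our only use of $d\neq0$. Thus $\tilde\Psi_{xxy},\tilde\Psi_{xyy}\ll|F\kappa|$, while
$$\tilde\Psi_{xxyy}=2F\kappa\big(x/y^3+y/x^3+O(\kappa)\big).$$
Expand $|\Sigma_2|^4$ over quadruples $t_a=Tx_a^2\in E\cap I$, and put
\begin{gather*}
\Phi(y)=\tilde\Psi(x_1,y)+\tilde\Psi(x_2,y)-\tilde\Psi(x_3,y)-\tilde\Psi(x_4,y),\\
\xi=x_1+x_2-x_3-x_4,\qquad p=(x_3-x_1)(x_4-x_1).
\end{gather*}
By the mean value theorem, with the derivatives taken at intermediate points,
$$\Phi'=\xi\tilde\Psi_{xy}+p\tilde\Psi_{xxy},\qquad\Phi''=\xi\tilde\Psi_{xyy}+p\tilde\Psi_{xxyy}.$$
Majorize the sum over $l$ using a smooth weight $\omega(1+lh)$. All derivatives of $\Phi$ are $O(H/m)$, and $|h\Phi'|\le1/2$. So Poisson summation replaces $\sum_l\omega\,e(\Phi)$ by $h^{-1}\int\omega\,e(\Phi)dy$, with a negligible error.

Put $\lambda=1+|F\xi|+|F\kappa p|$ and $\lambda_0=U/m$. Note that $|F\kappa p|\ll H^2/(Tm^3)=\lambda_0$. If $|\xi|\ge C|\kappa p|$ for a large absolute $C$, then $|\Phi'|\asymp|F\xi|\gg|\Phi''|$, and the integral is $O(\lambda^{-1})$. Otherwise $|\Phi''|\asymp|F\kappa p|$, and the integral is $O(\lambda^{-1/2})$. The second case occurs only for $\lambda\ll\lambda_0$.

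We count the quadruples, for all $I$ together, with $\lambda$ in a dyadic range. There are at most $R$ choices of $t_1$. Suppose $\lambda\ll\lambda_0$. The distances $|t_3-t_1|$ and $|t_4-t_1|$ are at most $H$, and their product is $O(\lambda m^3T)$. Splitting them dyadically above $U$, we find $\la B^2(\lambda m^3T/U^2+H/U)$ choices of $(t_3,t_4)$. Then $t_2$ lies in an interval of length $O(\lambda m)=O(U)$. These quadruples contribute
$$\la h^{-1}RB^3\big(\lambda_0^{1/2}m^3/M+H/U\big)\ll h^{-1}RB^3\,mM^{3/4}T^{1/4}.$$
For larger $\lambda$ there are $O(RB^3(H/U)^2\lambda/\lambda_0)$ quadruples, each of weight $h^{-1}\lambda^{-1}$. They contribute $O(h^{-1}RB^3m^3/M)$, which is smaller. This proves \eqref{44}.
\end{proof}

\subsubsection{Proof of Theorem \ref{local}: moments}
It suffices to treat $T\le n\le2T$, and the terms with $|c(n)|\le1$ are harmless. For one of the $O(\log T)$ dyadic values $V\ge1$, let $E_0$ be the set of $n$ with $V\le|c(n)|<2V$. Put $R=|E_0|$ and $W=RV^2\la T$.

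If $W\le T^{5/8}$, then $RV^p\le W^{p/2}$ suffices for $p=3,4,6$. Otherwise take $L=W(\log T)^{-A}$, with $A$ a large constant. Then $M_0\le M=T/L\le T^{2/5}$.

Let $E\subset E_0$ have at least $R/2$ elements. Sum Proposition \ref{cut} in absolute value over $E$ and apply Cauchy--Schwarz. For some class, amplitudes and $|a_n|\le1$, we get
$$R^2V^2\la\frac LM\Big\|\sum_jv_j\Big\|_2^2,\qquad v_j=w_j\sum_{n\in E}a_ne(n\varphi_j).$$
Pairs of neighbors contribute $\ll\sum_j\|v_j\|_2^2$ to the squared norm. This is $O(MR)$ by Parseval's identity, since $\varphi_j'\asymp1/M$ and the intervals $\varphi_j[-2,2]$ have bounded overlap modulo one. So $RW\la RL+(L/M)|\cH|$, where the power of $\log T$ is independent of $A$. For large $A$ we conclude that
\begin{equation}\label{large}
MR\la|\cH| .
\end{equation}

Suppose $M\ge T^{1/18}$, and take $E=E_0$. Proposition \ref{herm}(a) and \eqref{large} give $L^{1/2+\dl_0/8}\la MR$. Hence
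\begin{equation}\label{one}
RV^6=W^3/R^2\la T^2L^{-\dl_0/4},\qquad V^2\la(TM)^{1/2}.
\end{equation}

Suppose $M\le T^{1/6}$. Cut $[T,2T]$ into intervals of length $U=(TM)^{1/2}$, and call one of them heavy if $\sum|c(n)|^2$ over it exceeds $U(\log T)^A$. Let there be $k$ heavy intervals, with total sum $W'\ge kU(\log T)^A$. For large $A$, Corollary \ref{flat} forces $W'\le T^2/U^2=L\le W/2$. So the set $E$ of points of $E_0$ outside the heavy intervals has at least $R/2$ elements, and for it $B\la U/V^2$. Proposition \ref{herm}(b) and \eqref{large} give $T\la B^{12}M^{17}$, and therefore
\begin{equation}\label{twoV}
V^2\la T^{5/12}M^{23/12}.
\end{equation}

Now $RV^p\la(T/M)V^{p-2}$. For $M\le T^{1/18}$, \eqref{twoV} gives $RV^6\la T^{11/6}M^{17/6}\le T^{2-1/108}$. Together with \eqref{one} and $L\ge T^{3/5}$, this proves \eqref{six}.

For \eqref{low}, use \eqref{twoV} when $M\le T^{1/17}$ and \eqref{one} when $M\ge T^{1/17}$. In the two cases respectively,
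$$RV^3\la T^{29/24}M^{-1/24},\ \ T^{5/4}M^{-3/4};\qquad RV^4\la T^{17/12}M^{11/12},\ \ T^{3/2}M^{-1/2}.$$
The first two bounds are at most $T^{29/24}$, and the last two are at most $T^{25/17}$.

\subsubsection{Proof of Theorem \ref{local}: short intervals}
By monotonicity in $U$, at the cost of dividing $\dl$ by four, we may assume $U\ge T^{1/2}$. It suffices to bound the right side of \eqref{red} for a single $t$. So let $M=U$ and $\cZ=(z_j(t))_j$.

Put $\Lambda=T^{2/3}/U\le T^{1/6}$, so that $M/L^2=\Lambda^{-3}$. For bounded $\Lambda$, Corollary \ref{flat} suffices. Otherwise put $P=\Lambda^{\dl_0/20}$, and choose powers of two $F_0\asymp\Lambda^2/P$ and $F_1\asymp\Lambda^2P$. An \emph{$F$-square} is a square of the dyadic grid of mesh $F/L$.

We first remove clusters. For $F=1,2,4,\dots,F_0$ in turn, remove all remaining points from each $F$-square which still holds more than $CF^{1/2}$ of them. Let $n_\cS$ be the number removed from $\cS$. By \eqref{decay} and Schur's test, these points have $\cB\la n_\cS F^{-1/2}$. For $F=1$ this is trivial, and for $F>1$ the earlier steps give $\cB\la1$. If $C$ is large, at least half of the pairs among these points are not neighbors. So $\sum n_\cS^2\ll M^2F^2/L^2$ by Lemma \ref{count}(b). By Lemma \ref{L4}, all removed points together contribute to $L\Sigma(\cZ)$
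$$\la MF_0^{1/2}\asymp T^{2/3}P^{-1/2}.$$

Now consider the Gram matrix of the remaining points in an $F_1$-square. There are $O(P^4F_0^{1/2})$ such points. By \eqref{decay} and Schur's test, the entries coming from equal or adjacent $F_0$-squares form a matrix of norm $\la1$. The other entries are $O(F_0^{-1/2})$, so $\cB\la P^4$.

Put $N=P^8MF_1^2/L^2\asymp P^{10}\Lambda$. Call the $F_1$-square bad if it contains more than $N$ ordered pairs at distance at most $M^{-1/2}$. By Lemma \ref{count} there are $O(M)$ such pairs in all. So there are $O(P^{-8}L^2/F_1^2)$ bad squares.

In a square which is not bad, the other entries split into $O(P^4)$ blocks, one for each Whitney pair of $F$-squares with $F_0\le F<F_1$. Since $(F/L)N^{-1/2}\le M^{-1/2}$, Proposition \ref{two} applies, and bounded coefficients can be absorbed into its amplitudes. Thus a block has $\ell^\infty\to\ell^1$ norm $O(N^2F^{-1/2-\dl_0})$ and $\ell^1\to\ell^\infty$ norm $O(F^{-1/2})$. By the Riesz--Thorin theorem its $\ell^2$ operator norm is
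$$\ll NF^{-1/2-\dl_0/2}\ll P^{11}\Lambda^{-\dl_0}=P^{-9}.$$
Hence $\cB\la1$ for such a square.

Altogether $\sum_\cS\cB^2\la L^2/F_1^2$ over the $F_1$-squares. By Lemma \ref{L4}, the remaining points contribute $\la L^2/F_1\asymp T^{2/3}/P$. So $L\Sigma(\cZ)\la T^{2/3}\Lambda^{-\dl_0/40}$, which proves \eqref{short}. Theorems \ref{local} and \ref{main} follow.\qed

\section{Hyperbolic periods}
\subsection{Closed geodesics}
In the last two sections we take $\sigma=1/2$ to simplify the normalization. Let $a_\tau(x)=e^\tau x$, and suppose $x_0a_\ell=x_0$, so that $x_0$ lies on a closed geodesic of length $\ell$. The functionals
$$d^{\rm aut}_n(v)=\frac1\ell\int_0^\ell\phi_v(x_0a_\tau)\,e\Big(\frac{n\tau}\ell\Big)d\tau,\qquad d^{\rm mod}_n(v)=\int_0^\infty v(x)\,x^{s-1}e\Big(-\frac{n\log x}\ell\Big)dx$$
transform by the same character under the $a_\tau$. These act transitively on $(0,\infty)$, so $d_n^{\rm aut}=c_nd_n^{\rm mod}$ on $C_c^\infty(0,\infty)$. The $c_n$ are the hyperbolic Fourier coefficients.

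\begin{theorem}
The hyperbolic Fourier coefficients satisfy \eqref{six}, \eqref{low} and \eqref{short}.
\end{theorem}
\begin{proof}
Take $\varphi=\ell^{-1}\log x$ and $v=\chi_1(x)x^{-s}e(n\varphi)$, where $\chi_1\in C_c^\infty(0,\infty)$ and $\int\chi_1\,dx/x=1$. Then $d_n^{\rm mod}(v)=1$, so
$$c_n=d_n^{\rm aut}(v)=I_{x_0}(\chi\,e(n\varphi)),\qquad\chi(x)=x^{-s}\ell^{-1}\int_0^\ell\chi_1(e^{-\tau}x)\,d\tau .$$
Apply Theorem \ref{local} with $Q=\ell x$, $d=\ell^2$, conjugating as before for $n<0$.
\end{proof}

\section{Unipotent periods}
\subsection{Closed horocycles}
Let $n_\tau(x)=x+\tau$, and suppose $x_0n_1=x_0$. The unipotent Fourier coefficients are defined by
$$\int_0^1\phi_v(x_0n_\tau)e(n\tau)\,d\tau=c_n\int v(x)e(-nx)\,dx,\qquad v\in C_c^\infty(\RR).$$
For general lattices, the exponent $1/3$ for these coefficients is due to A. Good \cite{Go} and to J. Bernstein and A. Reznikov \cite{BR}.

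Taking $v=\chi_1(x)e(nx)$ with $\int\chi_1=1$, we get $c_n=I_{x_0}(\chi(x)e(nx))$, where $\chi(x)=\int_0^1\chi_1(x-\tau)d\tau$. This is the case $Q=1$ of Theorem \ref{local}. Here $d=0$, so Proposition \ref{herm}(b) is not available and we do not obtain \eqref{six} or \eqref{low}. The first assertion of Theorem \ref{local} gives the following.

\begin{theorem}
The unipotent Fourier coefficients of a cusp form satisfy \eqref{short}.
\end{theorem}

\begin{thebibliography}{HMQ}
\bibitem[BR]{BR} J. Bernstein, A. Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. 150 (1999).
\bibitem[BI]{BI} E. Bombieri, H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa 13 (1986).
\bibitem[FP]{FP} A. de Faveri, M. Pandey, \emph{The sixth moment of the Riemann zeta function}, arXiv:2610.01035.
\bibitem[Go]{Go} A. Good, \emph{Cusp forms and eigenfunctions of the Laplacian}, Math. Ann. 255 (1981).
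\bibitem[GM]{GM} L. Guth, J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann zeta-function}, Quart. J. Math. 29 (1978).
\bibitem[HMQ]{HMQ} R. Holowinsky, R. Munshi, Z. Qi, \emph{Beyond the Weyl barrier for $\mathrm{GL}(2)$ exponential sums}, arXiv:2104.05157.
\bibitem[H]{H} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).
\bibitem[I]{I} H. Iwaniec, \emph{Fourier coefficients of cusp forms and the Riemann zeta-function}, S\'em. Th\'eorie des Nombres, Bordeaux (1979/80).
\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, AMS, 2004.
\bibitem[J]{J} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Institute, 1987.
\bibitem[PC]{PC} A. Pearce-Crump, \emph{The sixth moment of a degree two $L$-function of arbitrary level}, arXiv:2609.39706.
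\bibitem[R1]{R1} A. Reznikov, \emph{Norms of geodesic restrictions for eigenfunctions on hyperbolic surfaces and representation theory}, arXiv:math/0403437.
\bibitem[R2]{R2} A. Reznikov, \emph{Rankin--Selberg without unfolding and bounds for spherical Fourier coefficients of Maass forms}, J. Amer. Math. Soc. 21 (2008).
\bibitem[RS]{RS} A. Reznikov, F. Su, \emph{Lattice points counting and bounds on periods of Maass forms}, arXiv:1610.08913.
\bibitem[SW]{SW} E. M. Stein, S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. 8 (2001).
\bibitem[V]{V} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\end{thebibliography}
\end{document}
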